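\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Pinching theorems for quaternionic K\"ahler manifolds and symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\cQ}{\mathcal{Q}}
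\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an irreducible symmetric space of noncompact type and of dimension greater than $6$, other than a real or complex hyperbolic space. We prove that a closed manifold whose curvature tensor is pointwise close to that of $X$ carries a nearby metric with the holonomy algebra of $X$. This metric is quaternionic K\"ahler if $X=\mathbb{H}H^n$, and is locally isometric to $X$ in all other cases, including the Cayley plane. The pinching constant depends only on $X$, and not on the diameter, volume or injectivity radius. In rank at least three the theorem holds for all complete manifolds. We also deform almost quaternionic K\"ahler structures with negative scalar curvature and arbitrary bounded curvature into quaternionic K\"ahler metrics, in dimension at least $20$.

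2020MSC: 53C26, 53C24, 53C35, 58J60.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}
A vanishing theorem deduced from an eigenvalue estimate does not depend on the size of the manifold. For example, suppose that a tensor $T$ on a closed manifold satisfies $\Delta T+T=E$, where $\Delta\ge -7/8$ and $|E|\le\theta|T|$. Then
\[
\tfrac18\|T\|^2\le(\Delta T+T,T)\le\theta\|T\|^2,
\]
and $T=0$ as soon as $\theta<1/8$. If $E$ is merely small, the same estimate bounds $T$ only in $L^2$, which gives no pointwise control when the volume is large. So, to turn an approximate geometric structure into an exact one, we look for an auxiliary equation with two properties. It should be solvable with uniform pointwise estimates, and the remaining error should satisfy a homogeneous equation.

In \cite{Ho}, Y. Homma derived the Bochner-Weitzenb\"ock formulas for gradients on quaternionic K\"ahler manifolds and improved the eigenvalue estimates of U. Semmelmann and G. Weingart \cite{SW}. For positive scalar curvature, recent preprints prove that all closed examples are symmetric \cite{O}, \cite{HLW}. For negative scalar curvature, it is not known which closed manifolds carry such a metric. We use eigenvalue estimates to prove existence theorems in this case. The method also applies to the holonomy groups of other symmetric spaces.

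The question we answer is the local pinching problem (see \cite{G2}): if the curvature tensor of $M$ is everywhere close to that of a symmetric space $X$, is $M$ a quotient of $X$? For real hyperbolic space, M. Gromov proved this with a pinching constant depending on the size of $M$ \cite{G1}, and Gromov and W. Thurston showed that the dependence is necessary \cite{GT}. We prove the following, with constants independent of the size of $M$. Here $X$ is irreducible and of noncompact type.
\begin{enumerate}
\item Let $\dim X>6$, and let $X$ be neither real nor complex hyperbolic. A complete manifold of finite volume with curvature close to that of $X$ has a nearby metric which is quaternionic K\"ahler if $X=\mathbb{H}H^n$, and locally isometric to $X$ otherwise (Theorem \ref{thm:A}).
\item If $X$ has rank at least three, no condition on the volume is needed (Theorem \ref{thm:B}).
\item On a closed manifold of dimension $4n\ge20$, an $\Sp(1)\Sp(n)$-structure with bounded local geometry, small torsion and almost constant negative scalar curvature can be deformed to a quaternionic K\"ahler structure. Its curvature need not be close to that of any symmetric space (Theorem \ref{thm:C}).
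\end{enumerate}
We do not decide whether the quaternionic K\"ahler metrics so obtained must be locally symmetric.

The closest earlier work is that of M. Min-Oo and E. Ruh, who proved comparison theorems for closed manifolds modelled on spaces of compact type \cite{MR1} and of noncompact type \cite{MR2}. The second paper corrects an almost flat Cartan connection by an $L^2$ vanishing theorem of Matsushima-Murakami type \cite{MM}, and our estimate in Section \ref{sec:3} is of the same type. This account of \cite{MR2} is from memory, and nothing below depends on it. We know of no earlier proof that is uniform in the size of $M$, or that covers noncompact $M$. Our auxiliary equation for the first two theorems is the Einstein equation. We solve it in the Bianchi gauge, as in \cite{Bi} and \cite{FP}, and the uniform estimate comes from a theorem of R. Bamler \cite{Ba}. For the third theorem, both steps come from the formulas in \cite{Ho}.

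Section \ref{sec:2} contains the calculations with Casimir elements, and Section \ref{sec:3} the eigenvalue estimate. We construct Einstein metrics in Section \ref{sec:4} and reduce their holonomy in Section \ref{sec:5}, which gives the first main theorem. The second and third are proved in Sections \ref{sec:6} and \ref{sec:7}. All manifolds are connected.

\section{Casimir elements and conformal weights}\label{sec:2}
Let $X=G/K$ be an irreducible symmetric space of noncompact type, where $G$ is the full isometry group. Let $\g=\kk\oplus V$ be the Cartan decomposition. We use the metric given by the Killing form, so that $\Ric=-\frac12g$. Let $\{e_i\}$ be an orthonormal basis of $V$. Let $\{Z_a\}$ be a basis of $\kk\subset\so(V)$ which is orthonormal for minus the Killing form of $\g$. The curvature tensor of $X$ is
\begin{equation}\label{eq:R0}
R_0(x,y)=-[x,y]=\sum_a\langle Z_ax,y\rangle Z_a .
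\end{equation}
We regard curvature tensors as elements of $S^2\so(V)$. The stabilizer of $R_0$ in $\mathrm{O}(V)$ is $K$. We write $\so(V)=\kk\oplus\m$ for the orthogonal decomposition. The orbit $\cO:=\mathrm{O}(V)\cdot R_0$ has tangent space $\m\cdot R_0\simeq\m$ at $R_0$. The Casimir element $C:=-\sum_aZ_a^2$ acts on every $K$-module.

\begin{lemma}\label{lem:casimir}
We have $C=\frac12$ on $V$ and $C=1$ on $\m$. For $T=\sum e_i\otimes T_i$ in $V\otimes\m$,
\begin{equation}\label{eq:CT}
\langle CT,T\rangle=\tfrac32|T|^2-2\sum_{i,j}\langle[R_0(e_i,e_j),T_i],T_j\rangle .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:R0}, $C=-\Ric$ on $V$. For $A$ in $\so(V)$, this gives $CA=A+2\sum Z_aAZ_a$. The first Bianchi identity yields
\[
\sum_aZ_aAZ_ax=\sum_iR_0(x,e_i)Ae_i=-\tfrac12\sum_iR_0(e_i,Ae_i)x,
\]
which is zero if $A\perp\kk$. Hence $CT=\frac32T-2\sum Z_ae_i\otimes[Z_a,T_i]$, and \eqref{eq:CT} follows from \eqref{eq:R0}.
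\end{proof}

On $V\otimes\Lambda^2V$ we set $\Theta:=-\sum_aZ_a\otimes Z_a$. Up to sign, its eigenvalues are the conformal weights for the holonomy algebra $\kk$. If $C_\Lambda$ is the Casimir element of the second factor, then
\begin{equation}\label{eq:theta}
C=\tfrac12+C_\Lambda+2\Theta .
\end{equation}

\begin{proposition}\label{prop:weights}
If $\dim X>6$, then $\Theta\le3/8$.
\end{proposition}
\begin{proof}
In a product of irreducible modules with highest weights $\beta$ and $\mu$, the Casimir element is largest on the summand of highest weight $\beta+\mu$, where $\Theta=\langle\beta,\mu\rangle$. So it suffices to bound $\langle\beta,\beta_1+\beta_2\rangle$, where $\beta$ is a weight of $V_{\mathbb C}$ and $\beta_1,\beta_2$ are the weights of two different vectors of a weight basis.

Extend a Cartan subalgebra $\mathfrak t$ of $\kk$ to one of $\g$, and let $\sigma$ be the Cartan involution. Each basis vector of non-zero weight corresponds to its own set of roots $\{\alpha,\sigma\alpha\}$, and has weight $(\alpha+\sigma\alpha)/2$. Long roots have squared length $1/h$, where $h$ is the dual Coxeter number of a simple factor of $\g_{\mathbb C}$. Different roots have inner product at most $1/(2h)$. If $\sigma\alpha\ne\alpha$, then $\alpha-\sigma\alpha$ vanishes on $\mathfrak t$ and so is not a root. Therefore $\langle\alpha,\sigma\alpha\rangle\le0$, and the weight has squared length at most $1/(2h)$.

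Suppose that $\g_{\mathbb C}$ is simple. The real forms of $A_1$, $A_2$ and $B_2$ give $\dim X\le6$, so $h\ge4$. If $\beta$ comes from a root with $\sigma\alpha\neq\alpha$, then $\langle\beta,\beta_1+\beta_2\rangle\le\sqrt2/h<3/8$. If $\beta=\alpha=\sigma\alpha$, then at most one of the two basis vectors corresponds to $\alpha$, and
\[
\langle\beta,\beta_1+\beta_2\rangle\le\frac1h+\frac1{2h}\le\frac38 .
\]
Suppose that $\g$ is complex. Then $\sigma$ fixes no root, and $h\ge3$ because $\g\ne\mathfrak{sl}(2,\mathbb C)$. The bound is $1/h\le1/3$.
\end{proof}

\section{A Bochner-Weitzenb\"ock formula and an eigenvalue estimate}\label{sec:3}
In Sections \ref{sec:3}--\ref{sec:6}, constants $c$ and the constants in $O(\cdot)$ depend only on $X$.

Let $(M,g)$ be a complete Riemannian manifold with a $K$-structure. The Levi-Civita connection splits as $\nabla=\bn+T$, where $\bn$ is a $K$-connection and the \textit{intrinsic torsion} $T$ is an $\m$-valued $1$-form. Let $\bar R$ be the curvature of $\bn$, and assume that $|T|+|\bar R-R_0|=O(\theta)$ for some $\theta\le1$. We also assume that
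\[
d\mu:=e^{-\theta r}d\mathrm{vol}
\]
is a finite measure, where $r$ is the distance from a point. We denote the inner product and norm of $L^2(\mu)$ by $(\cdot,\cdot)$ and $\|\cdot\|$, and set $N(\omega)^2:=\|\omega\|^2+\|\bn\omega\|^2$.

The Ricci identity and the divergence theorem take the form
\begin{gather}
(\bn^2_{ij}-\bn^2_{ji})\omega=R_0(e_i,e_j)\cdot\omega+O(\theta)(|\omega|+|\bn\omega|),\label{eq:ricci}\\
\int_M\sum_i\langle\bn_iY,e_i\rangle\,d\mu=O(\theta)\int_M|Y|\,d\mu .\label{eq:div}
\end{gather}
The second holds whenever $Y$ and $\bn Y$ are bounded, because $M$ is complete and $\mu$ is finite.

\begin{proposition}\label{prop:estimate}
Let $\dim X>6$. A section $\omega$ of $TM\otimes\Lambda^2M$ which is bounded together with its first two derivatives satisfies
\[
\|\bn\omega\|^2-(C\omega,\omega)\ge-\tfrac78\|\omega\|^2-c\theta N(\omega)^2 .
\]
\end{proposition}
\begin{proof}
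We regard $\omega$ as a vector valued $2$-form, and set $d=\sum e_i\wedge\bn_i$ and $\delta=-\sum\iota(e_i)\bn_i$. Then
\[
d\delta+\delta d=-\sum_i\bn^2_{ii}+\sum_{i,j}e_j\wedge\iota(e_i)(\bn^2_{ij}-\bn^2_{ji}).
\]
The operator $\sum_{i,j}\langle Z_ae_i,e_j\rangle e_j\wedge\iota(e_i)$ is the action of $Z_a$ on forms. By \eqref{eq:R0} and \eqref{eq:theta}, the last sum is, up to the error in \eqref{eq:ricci},
\[
\sum_a(1\otimes Z_a)(1\otimes Z_a+Z_a\otimes1)=-C_\Lambda-\Theta=-C+\tfrac12+\Theta .
\]
Integrating with \eqref{eq:div}, we have
\[
0\le\|d\omega\|^2+\|\delta\omega\|^2=\|\bn\omega\|^2+\big((-C+\tfrac12+\Theta)\omega,\omega\big)+O(\theta)N(\omega)^2 .
\]
Now apply Proposition \ref{prop:weights}.
\end{proof}

\begin{example}
For $X=\mathbb{H}H^n$, in the notation of \cite{Ho},
\[
(V\otimes\m)_{\mathbb C}=(H\oplus S^3H)\otimes(E\oplus\Lambda^{2,1}_0E\oplus\Lambda^3_0E).
\]
For $n\ge3$ all summands occur in differential forms, and on $X$ the operator $\bn^*\bn-C$ is the Laplace operator estimated there. Proposition \ref{prop:estimate} is a substitute for that estimate which is valid for every holonomy algebra $\kk$.
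\end{example}

\section{Einstein metrics on almost symmetric manifolds}\label{sec:4}
For a Riemannian manifold $(M,g)$ with $\dim M=\dim X$, we define
\[
\dev(g):=\sup_{x\in M}\ \min_u|u^*R_x-R_0|,
\]
where $u$ runs over the linear isometries $V\to T_xM$.

The curvature of a metric with $\Ric=-\frac12g$ satisfies
\begin{equation}\label{eq:einstein}
\sum_i(\nabla_iR)(e_i,\cdot)=0,\qquad\nabla^*\nabla R=\cQ(R).
\end{equation}
Here $\cQ(R)$ is a linear combination of $R$ and Hamilton's quadratic expression $R^2+R^\#$. We need three standard facts (see \cite{Ha}, \cite{BW}).
\begin{enumerate}
\item[(Q1)] $\cQ$ is the gradient of an $\mathrm{O}(V)$-invariant polynomial on $S^2\so(V)$. Hence $\langle\cQ(R),A\cdot R\rangle=0$ for $A$ in $\so(V)$.
\item[(Q2)] $\cQ$ maps $S^2\kk$ to itself, because $\kk$ is a subalgebra.
\item[(Q3)] $\cQ$ vanishes on $\cO$, by \eqref{eq:einstein} applied to $X$.
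\end{enumerate}

\subsection{Smoothing}
We call a sequence of complete manifolds $(M_l,g_l)$ \textit{almost symmetric} if $\dev(g_l)\to0$ and $\sup|\nabla^jR|\to0$ for every $j\ge1$.

\begin{lemma}\label{lem:smooth}
If $(M_l,g_l)$ are complete and $\dev(g_l)\to0$, there is an almost symmetric sequence $(M_l,\hat g_l)$ with $\sup|\hat g_l-g_l|\to0$. If $\Ric(g_l)=-\frac12g_l$, we can take $\hat g_l=g_l$.
\end{lemma}
\begin{proof}
Set $\mathcal E:=\Ric+\frac12g$ and run the normalized Ricci flow $\partial_tg=-2\mathcal E$ from $g_l$. By Shi's theorem \cite{Sh}, it exists with uniformly bounded curvature on a fixed interval $[0,t_0]$. At time $t_0$ all derivatives of the curvature are uniformly bounded. Let $\hat g_l$ be the metric at this time. We have $\partial_t\mathcal E=-\Delta_L\mathcal E-\mathcal E$, where $\Delta_L$ is the Lichnerowicz Laplacian. The maximum principle gives $|\mathcal E|\le c\,\dev(g_l)$ on $[0,t_0]$, so $\sup|\hat g_l-g_l|\to0$. If $\mathcal E=0$ initially, the flow is constant.

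Take any points $x_l$ in $M_l$, and lift both metrics by the exponential map of $g_l$ to a small ball of fixed radius. In harmonic coordinates near the origin, the $g_l$ are bounded in $W^{2,p}$ for every $p<\infty$. A subsequence converges in $C^1$ to a metric $g_\infty$. In these coordinates
\[
g^{ab}\partial_a\partial_bg_{ij}=-2\Ric_{ij}+P_{ij}(g,\partial g),
\]
and the right side converges uniformly. By interior $L^p$ estimates, the convergence is strong in $W^{2,p}_{\rm loc}$. Thus $g_\infty$ is a smooth Einstein metric whose curvature lies in $\cO$. By (Q3), $\nabla^*\nabla R=0$. Since $|R|$ is constant, $\nabla R=0$.

The lifts of $\hat g_l$ also converge uniformly to $g_\infty$, and all derivatives of their curvatures are bounded. So near the origin they subconverge in the smooth Cheeger-Gromov sense, and the limit is isometric to $g_\infty$. Hence the curvature of $\hat g_l$ at $x_l$ tends to $\cO$ and its derivatives tend to zero. Since the $x_l$ are arbitrary, this proves the lemma.
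\end{proof}

An almost symmetric sequence resembles $X$ on balls of any radius. Indeed, take points $x_l$ and frames $u_l$ at $x_l$ with $u_l^*R\to R_0$, and set
\begin{equation}\label{eq:psi}
\psi_l:=\exp_{x_l}\circ\,u_l\circ\exp_o^{-1}:X\to M_l .
\end{equation}
In parallel frames along radial geodesics of bounded length, $R$ tends to $R_0$ and its derivatives tend to zero. By the Jacobi equation and its derivatives, $\psi_l^*g_l$ converges smoothly on compact sets to the metric of $X$. We define H\"older norms on $M_l$ by pulling back to unit balls with such maps. The Schauder estimates are then uniform, with no assumption on the injectivity radius.

\subsection{The Einstein equation}
Let $L:=\Delta_L+1$ act on symmetric $2$-tensors. On $X$ it is the Einstein operator $\nabla^*\nabla-2\mathring R$. The following is the linear estimate underlying Bamler's stability theorem.

\begin{theorem}[\cite{Ba}]\label{thm:bamler}
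If $X$ is not a real or complex hyperbolic space, the $L^1$ norm of the heat kernel of $L$ on $X$ decays exponentially as $t\to\infty$.
\end{theorem}

A bounded solution of $(L+s)h=0$ satisfies $e^{-tL}h=e^{st}h$. Therefore, on such $X$,
\begin{equation}\label{eq:liouville}
(L+s)h=0,\quad s\ge0,\quad\sup|h|<\infty\quad\Longrightarrow\quad h=0 .
\end{equation}
This is all that we use from \cite{Ba}.

Let $\delta^*\xi$ be the symmetric part of $\nabla\xi$, and let $\beta=\delta+\frac12d\,\mathrm{tr}$ be the Bianchi operator. We recall that
\begin{equation}\label{eq:lin}
(\Ric+\tfrac12g)'(h)=\tfrac12Lh-\delta^*\beta h,\qquad2\beta\delta^*=\nabla^*\nabla-\Ric .
\end{equation}

\begin{proposition}\label{prop:einstein}
Let $X$ be neither real nor complex hyperbolic, and let $(M_l,g_l)$ be complete with $\dev(g_l)\to0$. For large $l$ there are metrics $g_l'$ with $\Ric=-\frac12g_l'$ which form an almost symmetric sequence and satisfy $\sup|g_l'-g_l|\to0$.
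\end{proposition}
\begin{proof}
By Lemma \ref{lem:smooth} we may assume that $(M_l,g_l)$ is almost symmetric. Fix $\alpha$ in $(0,1)$. For a sufficiently large fixed $s_0$, the maximum principle and an exhaustion show that $L+s_0:C^{2,\alpha}\to C^{0,\alpha}$ is invertible on $M_l$. We claim that, for large $l$,
\begin{equation}\label{eq:apriori}
\|h\|_{C^{2,\alpha}}\le c\|(L+s)h\|_{C^{0,\alpha}}\qquad(0\le s\le s_0).
\end{equation}
If not, the Schauder estimates give, along a subsequence, $h_l$ and $s_l$ with $\sup|h_l|=1$ and $(L+s_l)h_l\to0$ in $C^{0,\alpha}$. Choose $x_l$ with $|h_l(x_l)|\ge\frac12$. Then $\psi_l^*h_l$ subconverges to a non-zero bounded solution of $(L+s)h=0$ on $X$, contrary to \eqref{eq:liouville}. This proves \eqref{eq:apriori}. By the continuity method, $L$ has a uniformly bounded inverse.

Consider the map
\[
\Phi(g'):=\Ric(g')+\tfrac12g'+\delta^*_{g'}\beta_{g_l}(g')
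\]
from a neighborhood of $g_l$ in $C^{2,\alpha}$ to $C^{0,\alpha}$. We have $\Phi(g_l)\to0$. The derivative at $g_l$ is $\frac12L$, and the second derivative is uniformly bounded near $g_l$. The contraction principle gives $g_l'$ with $\Phi(g_l')=0$ and $\|g_l'-g_l\|_{C^{2,\alpha}}\to0$. It is smooth by elliptic regularity.

Apply the Bianchi operator of $g_l'$ to the equation. By \eqref{eq:lin}, the bounded form $\xi=\beta_{g_l}(g_l')$ satisfies $(\nabla^*\nabla-\Ric)\xi=0$ for the metric $g_l'$. Since $\Ric\le-\frac14g_l'$, the Omori-Yau maximum principle gives $\xi=0$. Thus $g_l'$ is Einstein. As $\dev(g_l')\to0$, the sequence is almost symmetric by Lemma \ref{lem:smooth}.
\end{proof}

\section{Reduction of the holonomy}\label{sec:5}
Let $(M,g)$ be complete, with
\begin{equation}\label{eq:small}
\Ric=-\tfrac12g,\qquad\dev(g)+\sup|\nabla R|\le\theta ,
\end{equation}
where $\theta$ is small. All derivatives of $R$ are bounded, since $g$ is Einstein with bounded curvature. The frames in which $R_0$ is the point of $\cO$ nearest to $R$ form a $K$-structure. In these frames
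\[
R=R_0+S,\qquad S\perp\m\cdot R_0,\qquad|S|\le\theta .
\]
Since $\bn R_0=0$, we have
\begin{equation}\label{eq:nablaR}
\nabla_xR=\bn_xS+T_x\cdot R,\qquad\bn_xS\perp\m\cdot R_0 .
\end{equation}
Projecting onto $\m\cdot R_0$, we see that $T$ and $\bn S$ are linear functions of $\nabla R$ whose coefficients depend smoothly on $S$. So $|T|+|\bn S|=O(\theta)$, and all derivatives of $T$ are bounded.

Let $R^\kk$ and $R^\m$ be the two parts of the $\so(V)$-valued $2$-form $R$. From $\nabla=\bn+T$ we get
\begin{equation}\label{eq:gauss}
R^\kk=\bar R+O(|T|^2),\qquad R^\m(e_i,e_j)=\bn_iT_j-\bn_jT_i+O(|T|^2),
\end{equation}
where $\bn_iT_j$ means $(\bn_{e_i}T)(e_j)$. In particular $\bar R=R_0+O(\theta)$.

\begin{proposition}\label{prop:holonomy}
Let $\dim X>6$. There is $\theta>0$ such that every complete manifold satisfying \eqref{eq:small} and $\int_Me^{-\theta r}d\mathrm{vol}<\infty$ has $T=0$. Its holonomy group is contained in $K$ and has Lie algebra $\kk$.
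\end{proposition}
\begin{proof}
We first show that $\dv T:=\sum\bn_iT_i$ satisfies
\begin{equation}\label{eq:divT}
|\dv T|\le c\theta(|T|+|\bn T|).
\end{equation}
Differentiating \eqref{eq:nablaR} and using \eqref{eq:einstein}, we have
\[
-\cQ(R)=\sum_i\bn^2_{ii}S+(\dv T)\cdot R_0+O(\theta)(|T|+|\bn T|).
\]
Take the inner product with $A\cdot R_0$, where $A$ is a unit vector in $\m$. The first term on the right drops out. By (Q1), the left side becomes $\langle\cQ(R),A\cdot S\rangle$.

Write $S=S_0+S_1$ with $S_0\in S^2\kk$ and $S_1\perp S^2\kk$. The pair symmetry of $R$ and \eqref{eq:gauss} give
\[
|S_1|\le c|R^\m|\le c(|T|+|\bn T|).
\]
We have $\cQ(R)=\cQ(R_0+S_0)+O(|S_1|)$. By (Q2) and (Q3), $\cQ(R_0+S_0)$ lies in $S^2\kk$ and is $O(\theta)$. Moreover $A\cdot S_0\perp S^2\kk$, because $[\m,\kk]\subset\m$. Hence $\langle\cQ(R),A\cdot S\rangle=O(\theta|S_1|)$, which proves \eqref{eq:divT}.

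Next we take the $\m$-part of the first equation in \eqref{eq:einstein}. Write $R^0_{ij}=R_0(e_i,e_j)$ and sum over repeated indices. Since $R_0$ takes values in $\kk$,
\[
(\bn_iR^\m)(e_i,e_j)-[R^0_{ij},T_i]=O(\theta)|T| .
\]
Take the inner product with $T_j$, integrate against $\mu$, and use \eqref{eq:div} and \eqref{eq:gauss}. With $N=N(T)<\infty$, we obtain
\[
\|\bn T\|^2-(\bn_jT_i,\bn_iT_j)+([R^0_{ij},T_i],T_j)=O(\theta)N^2 .
\]
We have $(R^0_{ij}\cdot T)(e_i)=[R^0_{ij},T_i]-\frac12T_j$. So two integrations by parts and \eqref{eq:ricci} give
\[
(\bn_jT_i,\bn_iT_j)=\|\dv T\|^2-([R^0_{ij},T_i],T_j)+\tfrac12\|T\|^2+O(\theta)N^2 .
\]
Combining these two equations with \eqref{eq:divT} and \eqref{eq:CT}, we find
\begin{equation}\label{eq:key}
\|\bn T\|^2-(CT,T)+\|T\|^2=O(\theta)N^2 .
\end{equation}

Now $T$ is a section of the bundle associated to $V\otimes\m\subset V\otimes\Lambda^2V$. By Proposition \ref{prop:estimate}, the left side of \eqref{eq:key} is at least $\frac18\|T\|^2-c\theta N^2$. Thus $\|T\|^2\le c\theta N^2$. Substituting this in \eqref{eq:key} gives $\|\bn T\|^2\le c\theta N^2$. For small $\theta$ we conclude that $N=0$.

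So the $K$-structure is parallel. The holonomy algebra contains the image of $R$, whose dimension is at least $\dim\kk$ because $R$ is close to $R_0$.
\end{proof}

We denote by $v(g):=\limsup_{r\to\infty}r^{-1}\log\mathrm{vol}\,B(x,r)$ the exponential growth rate of the volume. It is zero if $M$ is closed or has finite volume. We can now state the first main theorem.

\begin{theorem}\label{thm:A}
Let $X$ be an irreducible symmetric space of noncompact type with $\dim X>6$, which is not a real or complex hyperbolic space. For every $\eta>0$ there is $\varepsilon=\varepsilon(X,\eta)>0$ with the following property. If $(M,g)$ is complete, $\dev(g)\le\varepsilon$ and $v(g)\le\varepsilon$, then $M$ has a complete Einstein metric $g'$ with $|g'-g|_g\le\eta$ and $\dev(g')\le\eta$ such that
\begin{enumerate}
\item if $X=\mathbb{H}H^n$, then $g'$ is quaternionic K\"ahler;
\item otherwise, $g'$ is locally isometric to $X$.
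\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that there is a sequence of counterexamples with $\varepsilon\to0$. For large $l$, the metrics $g_l'$ of Proposition \ref{prop:einstein} satisfy the two bounds by $\eta$. They also satisfy the hypotheses of Proposition \ref{prop:holonomy}, since $v(g_l')\to0$. So their holonomy groups lie in $K$ and have Lie algebra $\kk$. If $X=\mathbb{H}H^n$, they are quaternionic K\"ahler.

If $X$ has rank at least two, the restricted holonomy group is irreducible and is not transitive on the unit sphere. So $g_l'$ is locally symmetric by the Berger-Simons theorem \cite{Si}. The only remaining space is the Cayley plane, and a metric with restricted holonomy $\mathrm{Spin}(9)$ is locally symmetric \cite{A}, \cite{BG}. In both cases $S=R-R_0$ is a $\kk$-invariant curvature tensor with values in $\kk$. It is therefore the curvature tensor of a symmetric space. It is Ricci-flat, so $S=0$. Thus $g_l'$ is locally isometric to $X$. In every case we have a contradiction.
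\end{proof}

The arithmeticity theorems \cite{Ma}, \cite{C}, \cite{GS} and the vanishing theorem in \cite{SW} give the next corollary.

\begin{corollary}
For $X$ as in Theorem \ref{thm:A}, there is $\varepsilon(X)>0$ such that the following holds for every closed manifold with $\dev(g)\le\varepsilon(X)$. If $X\ne\mathbb{H}H^n$, then $M$ is diffeomorphic to $\Gamma\backslash X$ for an arithmetic lattice $\Gamma$. If $X=\mathbb{H}H^n$, the odd Betti numbers of $M$ vanish in degrees less than $n$.
\end{corollary}

\begin{remark}
Closeness of the curvature tensor cannot be replaced by bounds on the sectional curvature. There are exotic Cayley hyperbolic manifolds whose sectional curvature is almost $1/4$-pinched \cite{AF}. By Theorem \ref{thm:A} and Mostow rigidity, none of them has a metric with $\dev(g)\le\varepsilon(X)$.
\end{remark}

\begin{remark}
The growth condition in Proposition \ref{prop:holonomy} cannot be omitted in general. The Cayley plane is a limit of non-symmetric homogeneous Einstein manifolds \cite{He}.
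\end{remark}

\section{Symmetric spaces of rank at least three}\label{sec:6}
We now replace the $L^2$ estimate by a vanishing theorem for bounded forms. Vanishing below the rank is a familiar phenomenon \cite{BoW}, \cite{BBBS}. The proof below combines Kostant's theorem with integration along a flow, as used by P. Pansu \cite{P}.

The Maurer-Cartan form gives a flat connection on the bundle $G\times_K\g$ over $X$. We use a fiber metric coming from a $K$-invariant inner product on $\g$. We write $C_b^\infty$ for sections which are bounded with all their derivatives.

\begin{lemma}\label{lem:bounded}
If $X$ has rank at least three, every closed $\g$-valued $2$-form $f$ in $C_b^\infty$ has a primitive in $C_b^\infty$.
\end{lemma}
\begin{proof}
Identify $X$ with the Iwasawa group $AN$, whose Lie algebra is $\mathfrak b=\fa\oplus\n$. Let $\cU$ be the space of finite sums of distributions $P\phi$, where $P$ is a left invariant differential operator and $\phi\in L^\infty(AN)$. The $\g$-valued forms with coefficients in $\cU$ constitute the Lie algebra complex $\Lambda\mathfrak b^*\otimes\g\otimes\cU$. We show that its second cohomology is zero.

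Grade $\Lambda\mathfrak b^*\otimes\g$ by the eigenvalues of an element in the positive chamber of $\fa$. The part of the differential in which $\n$ acts on $\cU$ strictly lowers the grading, and the rest preserves it. We obtain a finite filtration, and in the graded complex $\n$ acts trivially on $\cU$. By the Hochschild-Serre spectral sequence, it suffices to prove
\begin{equation}\label{eq:HS}
H^*(\fa;H^j(\n;\g)\otimes\cU)=0\qquad(j\le2).
\end{equation}

By Kostant's theorem \cite{K}, each $\fa$-weight $\nu$ of $H^j(\n;\g)$ is the restriction of $w(\vartheta+\rho)-\rho$. Here $\vartheta$ is the highest root of a simple factor of $\g_{\mathbb C}$, $\rho$ is half the sum of the positive roots, and $w$ is a product of $j$ simple reflections. So $\nu-\vartheta|_{\fa}$ is a combination of at most two simple restricted roots. Since $\dim\fa\ge3$, these roots vanish on some $Y\ne0$ in the closed positive chamber. Then $\nu(Y)=\vartheta(Y)>0$.

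Let $r_t$ be right translation by $\exp(-tY)$. Every left invariant operator is a sum of operators $P$ with $r_tP=e^{-\lambda t}Pr_t$ and $\lambda\ge0$. Hence $\int_0^\infty e^{-t\nu(Y)}r_t\,dt$ maps $\cU$ to itself, and it inverts $Y+\nu(Y)$. An element of $\fa$ acts as zero on $\fa$-cohomology, so \eqref{eq:HS} follows.

Thus $f=da_0$, where $a_0$ has coefficients in $\cU$. Let $\Box=dd^*+d^*d$. Its heat kernel is $G$-invariant and has Gaussian decay with all its derivatives. Therefore
\[
a=e^{-\Box}a_0+d^*\int_0^1e^{-t\Box}f\,dt
\]
is in $C_b^\infty$, and $da=f$.
\end{proof}

\begin{theorem}\label{thm:B}
Let $X$ be an irreducible symmetric space of noncompact type and of rank at least three. For every $\eta>0$ there is $\varepsilon=\varepsilon(X,\eta)>0$ such that every complete manifold with $\dev(g)\le\varepsilon$ has a complete metric $g'$ which is locally isometric to $X$ and satisfies $|g'-g|_g\le\eta$.
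\end{theorem}
\begin{proof}
By Proposition \ref{prop:einstein}, it suffices to consider an almost symmetric sequence with $\Ric=-\frac12g$, and to show that $s_l:=\sup(|S|+|\nabla R|)$ is zero for large $l$. Suppose that $s_l>0$ along a subsequence.

By \eqref{eq:einstein}, $\nabla R$ satisfies a homogeneous linear elliptic equation with uniformly smooth coefficients. So $\nabla^jR=O(s_l)$ for each $j\ge1$. By \eqref{eq:nablaR}, the same holds for $T$, $S$ and each of their derivatives. Choose $x_l$ where $|S|+|\nabla R|\ge s_l/2$, and pull back by \eqref{eq:psi}. A subsequence of $(T,S)/s_l$ converges to a non-zero pair $(\dot T,\dot S)$ in $C_b^\infty$ on $X$. It satisfies
\begin{equation}\label{eq:limit}
\dot S\perp\m\cdot R_0,\qquad\Ric(\dot S)=0,\qquad\dot S^\m(e_i,e_j)=\nabla_i\dot T_j-\nabla_j\dot T_i .
\end{equation}

On $M_l$, the solder form and $\bn$ make up a $\g$-valued Cartan connection. The $V$-part of its curvature is the torsion of $\bn$, and the $\kk$-part is $\bar R-R_0$. Divide its Bianchi identity by $s_l$ and pass to the limit. We find that
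\[
f(x,y):=(\dot T_yx-\dot T_xy)+\dot S^\kk(x,y)
\]
is a closed $\g$-valued form on $X$. By Lemma \ref{lem:bounded}, $f=da$ with $a$ in $C_b^\infty$.

Add $\tau a$ to the flat Cartan connection of $X$. For small $\tau$, this defines a metric $g_\tau$ with a $K$-structure and a $K$-connection $\bn^\tau$. The Cartan curvature is $\tau f+O(\tau^2)$. A metric connection is determined by its torsion, so the Levi-Civita connection of $g_\tau$ is $\bn^\tau+\tau\dot T+O(\tau^2)$. By \eqref{eq:limit}, in adapted frames,
\begin{equation}\label{eq:var}
R(g_\tau)=R_0+\tau\dot S+O(\tau^2),\qquad\nabla R(g_\tau)=\tau(\nabla\dot S+\dot T\cdot R_0)+O(\tau^2).
\end{equation}
Thus $h=\partial_\tau g_\tau|_{\tau=0}$ is an infinitesimal Einstein deformation in $C_b^\infty$.

The maximum principle gives $\xi$ in $C_b^\infty$ with $(\nabla^*\nabla+\frac12)\xi=2\beta h$. By \eqref{eq:lin}, $h-\delta^*\xi$ is annihilated by $\beta$ and hence by $L$. So $h=\delta^*\xi$ by \eqref{eq:liouville}. To first order, $g_\tau$ is therefore a pull-back of the symmetric metric. By \eqref{eq:var}, $\dot S$ is tangent to $\cO$ and $\nabla\dot S+\dot T\cdot R_0=0$. Then \eqref{eq:limit} gives $\dot S=0$, and so $\dot T=0$. This is a contradiction.
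\end{proof}

\begin{example}
Theorem \ref{thm:A} applies to all quaternionic K\"ahler symmetric spaces of noncompact type and of dimension at least $8$. Theorem \ref{thm:B} applies to those of $\mathrm{SO}(n,4)$ for $n\ge3$, $F_4$, $E_6$, $E_7$ and $E_8$. The only irreducible spaces of higher rank not covered by Theorem \ref{thm:A} are those of $\mathrm{SL}(3,\mathbb R)$ and $\mathrm{SO}(3,2)$.
\end{example}

\section{Almost quaternionic K\"ahler manifolds}\label{sec:7}
In this section the model is no longer a symmetric space. Let $(M,g)$ be a closed $4n$-manifold with an $\Sp(1)\Sp(n)$-structure, intrinsic torsion $T$ and scalar curvature $\kappa$. We assume that $n\ge5$ and
\begin{equation}\label{eq:aqk}
|\nabla^jR|+|\nabla^jT|\le\Lambda\quad(0\le j\le4),\qquad|T|+|\kappa+8n(n+2)|\le\varepsilon .
\end{equation}
Constants now depend only on $n$ and $\Lambda$. Integrals are taken with the Riemannian measure, and H\"older norms are defined on local lifts by the exponential map.

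By interpolation, $T$ and $\kappa+8n(n+2)$ are $O(\theta)$ in $C^3$, where $\theta\to0$ as $\varepsilon\to0$. By \eqref{eq:gauss}, the curvature of $\bn$ is then $O(\theta)$-close in $C^2$ to a field of quaternionic K\"ahler curvature tensors with scalar curvature $-8n(n+2)$. We write $\approx$ for equality of operators up to a first order operator whose coefficients are $O(\theta)$ in $C^1$.

\subsection{Estimates on $S^{j+2}H\otimes\Lambda^jE$}
We recall the formulas of \cite[Section 8]{Ho}. On $S^kH\otimes\Lambda^a_0E$ with $a\ge1$, there are gradients $D_{N,\nu}$ for $N=\pm1$ and $\nu=1,a+1,-a$. Their targets are $S^{k+N}H$ tensored with $\Lambda_0^{a,1}E$, $\Lambda_0^{a+1}E$ and $\Lambda_0^{a-1}E$, respectively. Set $B_{N,\nu}=D_{N,\nu}^*D_{N,\nu}$ and
\[
W_1=-k,\quad W_{-1}=k+2,\qquad w_1=-1,\quad w_{a+1}=a,\quad w_{-a}=2n-a+2 .
\]
Then
\begin{equation}\label{eq:homma}
\begin{split}
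&\sum B_{N,\nu}\approx\bn^*\bn,\qquad\sum w_\nu B_{N,\nu}\approx-2a(2n-a+2),\\
&\sum W_NB_{N,\nu}\approx-2nk(k+2),\\
&\sum W_Nw_\nu(w_\nu-n-1)B_{N,\nu}\approx-2k(k+2)a(2n-a+2).
\end{split}
\end{equation}
On $S^kH$ we have
\begin{equation}\label{eq:SkH}
\tfrac{2(k+1)}{k+2}B_{1,1}\approx\bn^*\bn+2nk .
\end{equation}
In \cite{Ho} these are exact identities, obtained by applying equivariant linear maps to the Ricci identity. So they hold here with the stated errors. The hyper-K\"ahler part of the curvature does not appear in them.

Let $Q=S^2H$ be the real rank three bundle of the structure, with its induced connection $A$. The part of $\Lambda^jM\otimes Q$ with the largest $\Sp(1)$-weight is $\cA_j:=S^{j+2}H\otimes\Lambda^jE$. Projecting $\sum e_i\wedge\bn_i$ gives operators $\partial_j:\cA_j\to\cA_{j+1}$, as in Salamon's complexes \cite{Sa}. Their symbols symmetrize in $H$ and skew-symmetrize in $E$, and they form a complex. Moreover $\partial_1\partial_0\approx0$, since the model curvature acting on a section of $Q$ has no component of weight $4$.

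On $\cA_1$, add to the first formula in \eqref{eq:homma} the other three, multiplied by $1$, $-\frac{n+2}{5(n+1)}$ and $\frac1{5(n+1)}$. The result is
\[
\tfrac{16}5B_{1,2}+\tfrac{4(n+4)}5B_{1,-1}+4nB_{-1,-1}\approx\bn^*\bn+2(n-4).
\]
Up to non-zero factors, these three gradients are the two components of $\partial_1$ and the principal part of $\partial_0^*$. We rescale the inner products on $\cA_0$ and on the two summands of $\cA_2=(S^4H\otimes\Lambda^2_0E)\oplus S^4H$ so that
\begin{equation}\label{eq:max}
\partial_1^*\partial_1+\partial_0\partial_0^*\approx\bn^*\bn+2(n-4).
\end{equation}
This will give the pointwise estimate. The integral estimate is the following.

\begin{lemma}\label{lem:A2}
If $\theta$ is small, every section $\Psi$ of $\cA_2$ satisfies
\[
N(\Psi)^2\le c(\|\partial_1^*\Psi\|^2+\|\partial_2\Psi\|^2).
\]
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_2+\Psi_0$ along the two summands. Then
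\[
\partial_1^*\Psi=P_2\Psi_2+P_0\Psi_0,\qquad\partial_2\Psi=(bD_{1,3}\Psi_2,\ U_2\Psi_2+U_0\Psi_0),
\]
where $b\ne0$. Up to terms of order zero which are $O(\theta)$, the operators $P_2,P_0,U_2,U_0$ are non-zero multiples of $D_{-1,-2},D_{-1,1},D_{1,-2},D_{1,1}$.

We first remove the cross terms. In $T^*M\otimes T^*M$, the module $\Lambda^2_0E$ occurs in the symmetric part once, with trivial $\Sp(1)$-action. In the skew part it occurs only in $S^2H\otimes\Lambda^2_0E$, on which the curvature is $O(\theta)$. Hence there is a single second order operator $\mathcal D$ with $P_2^*P_0\approx b_1\mathcal D$ and $U_2^*U_0\approx b_2\mathcal D$. On symbols, $\partial_2\partial_1=0$ gives $U_2P_2^*=-U_0P_0^*$, and so
\[
(U_0^*U_2)(P_2^*P_0)=-(U_0^*U_0)(P_0^*P_0).
\]
The symbols of the two factors on the right are positive scalars. Thus $b_1b_2<0$, and $t:=-b_1/b_2$ is positive. Up to $O(\theta)N(\Psi)^2$, the sum $\|\partial_1^*\Psi\|^2+t\|\partial_2\Psi\|^2$ equals
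\[
\|P_2\Psi_2\|^2+\|P_0\Psi_0\|^2+t\big(\|bD_{1,3}\Psi_2\|^2+\|U_2\Psi_2\|^2+\|U_0\Psi_0\|^2\big).
\]

By \eqref{eq:SkH}, this controls $N(\Psi_0)^2$. For $(k,a)=(4,2)$, we solve \eqref{eq:homma} modulo linear combinations of $B_{1,3}$, $B_{1,-2}$ and $B_{-1,-2}$. We find
\[
B_{-1,3}+\tfrac83(n-2)\equiv0,\qquad\bn^*\bn\equiv16 .
\]
Since $B_{-1,3}\ge0$, the first relation controls $\|\Psi_2\|^2$. The second then controls $\|\bn\Psi_2\|^2$. The errors are absorbed for small $\theta$.
\end{proof}

\subsection{Existence of quaternionic K\"ahler metrics}
We deform the connection on $Q$ and recover the metric from its curvature, as in the four-dimensional theory of \cite{FKP}.

\begin{theorem}\label{thm:C}
For $n\ge5$ and $\Lambda,\eta>0$ there is $\varepsilon=\varepsilon(n,\Lambda,\eta)>0$ with the following property. Every closed $4n$-manifold with an $\Sp(1)\Sp(n)$-structure satisfying \eqref{eq:aqk} has a quaternionic K\"ahler metric $g'$ of scalar curvature $-8n(n+2)$ with $|g'-g|_g\le\eta$.
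\end{theorem}
\begin{proof}
Let $I_1,I_2,I_3$ be a local frame of complex structures, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. The curvature $F_A$ is $O(\theta)$-close in $C^2$ to a fixed non-zero multiple $F_0$ of $\sum\omega_i\otimes I_i$. In each fiber of $\Lambda^2M\otimes Q$, let $\mathcal Z$ be the orbit of $F_0$ under $\mathrm{GL}(4n,\mathbb R)$. It is also invariant under rotations of $Q$. Its tangent space at $F_0$ is
\[
\mathfrak{gl}(4n)/\mathfrak{sp}(n)=(S^2H\otimes S^2E)\oplus(S^2H\otimes\Lambda^2E)\oplus\Lambda^2E ,
\]
which is a complement of $\cA_2$. So every $F$ near $F_0$ decomposes smoothly as $F=F'+\Psi(F)$, with $F'\in\mathcal Z$ and $\Psi(F)\in\cA_2$. The derivative of $\Psi$ at $F_0$ is the projection onto $\cA_2$.

For a section $a$ of $\cA_1\subset T^*M\otimes Q$, we consider the auxiliary equation
\begin{equation}\label{eq:aux}
\partial_1^*\Psi(F_{A+a})+\partial_0\partial_0^*a=0 .
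\end{equation}
The left side maps a neighborhood of $0$ in $C^{2,\alpha}$ to $C^{0,\alpha}$, with bounded second derivative. Its value at $0$ is $O(\theta)$. By \eqref{eq:max}, its derivative at $0$ is $O(\theta)$-close to $\bn^*\bn+2(n-4)$. Since $n\ge5$, this operator has a uniformly bounded inverse, by the maximum principle and the Schauder estimates. Hence \eqref{eq:aux} has a solution with $\|a\|_{C^{2,\alpha}}=O(\theta)$, which is smooth by ellipticity. Write $F_{A+a}=F'+\Psi$. We show that $\Psi=0$.

Set $f=\partial_0^*a$. By \eqref{eq:SkH} and \eqref{eq:aux}, $N(f)\le c\|\partial_0f\|=c\|\partial_1^*\Psi\|$. Also
\[
\|\partial_1^*\Psi\|^2=-(\Psi,\partial_1\partial_0f)\le c\theta\|\Psi\|N(f).
\]
Thus $\|\partial_1^*\Psi\|\le c\theta\|\Psi\|$.

The form $F'$ defines a new $\Sp(1)\Sp(n)$-structure, $O(\theta)$-close to the given one. Differentiate $F'$ with the Levi-Civita connection of $g$ and the connection $A+a$. The result lies in $T^*M\otimes T_{F'}\mathcal Z$, whose $\Sp(1)$-weights for the new structure are at most $3$. So $d^{A+a}F'$ has no component of weight $5$ for this structure. By the Bianchi identity, neither has $d^{A+a}\Psi$. Comparing the old and new projections, we get $|\partial_2\Psi|\le c\theta(|\Psi|+|\bn\Psi|)$.

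Lemma \ref{lem:A2} now gives $N(\Psi)\le c\theta N(\Psi)$, so $\Psi=0$. Thus $F_{A+a}=F'$. Let $g'$ be the metric of the new structure. Its fundamental $4$-form is a constant multiple of $\langle F'\wedge F'\rangle$, and is closed by the Bianchi identity. In dimension at least $12$, this implies that $g'$ is quaternionic K\"ahler \cite{Sw}.

Finally, the map $b\mapsto[b\wedge F']$ on $Q$-valued $1$-forms is injective, as one sees by restricting to quaternionic lines. Both $A+a$ and the connection induced by $g'$ make $F'$ closed, so they coincide. The curvature of this connection is the same multiple of the new K\"ahler forms as $F_0$ is of the old ones. Hence $g'$ has scalar curvature $-8n(n+2)$.
\end{proof}

\end{document}
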